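\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,fullpage}
\usepackage[colorlinks]{hyperref}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Cc}{\mathbf{C}}
\newcommand{\Aa}{\mathbf{A}}
\newcommand{\Pp}{\mathbf{P}}
\newcommand{\Gg}{\mathbf{G}}
\newcommand{\Ql}{\overline{\mathbf{Q}}_\ell}
\newcommand{\mcG}{\mathscr{G}}
\newcommand{\mcL}{\mathscr{L}}
\newcommand{\mcX}{\mathscr{X}}
\newcommand{\wass}{\mathscr{W}_1}
\newcommand{\pD}{{}^{p}D}
\newcommand{\pH}{{}^{p}H}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\Tr}{tr}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\SU}{SU}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
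\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Convolution powers and power-saving equidistribution]{Convolution powers and power-saving equidistribution of arithmetic Fourier transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier transform of a trace function on any connected commutative algebraic group over a field with $q$ elements is equidistributed with an error $O(q^{-\alpha})$ in Wasserstein distance. The estimate is uniform in the characteristic and in the monodromy group. The main step shows that the complexity of the constituents of the $n$-th convolution power of a perverse sheaf grows polynomially with $n$, which answers a question of Kowalski and Untrau.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Quantitative equidistribution of arithmetic Fourier transforms}

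\subsection{Introduction}

Let $G$ be a connected commutative algebraic group over a finite field $k$ with $q$ elements, and let $M$ be an $\ell$-adic perverse sheaf on $G$, pure of weight $0$, with trace function $t_M$. The \emph{arithmetic Fourier transform} of $M$ is the family of sums
\[
S(M,\chi)=\sum_{x\in G(k)}\chi(x)t_M(x)
\]
indexed by the characters $\chi$ of $G(k)$. Examples include Gauss and Jacobi sums, and the linear coefficients of $L$-functions over function fields twisted by ray class characters.

Katz~\cite{katz} discovered that, for $G=\Gg_m$, these sums are distributed like the traces of random elements of a compact group $K$, which is defined by means of convolution. Forey, Fres\'an and Kowalski~\cite{ffk} extended this to every $G$, and Zurbuchen~\cite{zur} constructed the Frobenius conjugacy classes in this generality. These last two works mainly concern the ``vertical'' limit, in which $M$ is fixed and $k$ is replaced by its extensions. In varying characteristic, equidistribution is known for $\Gg_m$~\cite[Ch.\,28]{katz}, for $\Gg_a^d$~\cite{sffk}, and, by recent work of Bah and Shuddhodan~\cite{bs}, for $\Gg_m^d$.

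Much less is known about the rate of convergence. Kowalski and Untrau~\cite{ku} measure it by the Wasserstein distance
\[
\wass(\mu,\nu)=\sup_{u\ 1\text{-Lipschitz}}\Bigl|\int u\,d\mu-\int u\,d\nu\Bigr|.
\]
For connected $K$, they obtain the rate $q^{-1/\dim K}$ in Deligne's equidistribution theorem, but only $1/\log q$ in Katz's theorem~\cite[Th.\,4.11]{ku}. They note that the same loss occurs for other groups. The Weyl sums are controlled by Sawin's complexity~\cite{sffk}, and each convolution may multiply the complexity by a constant, so that only representations of degree $O(\log q)$ can be used. They ask in~\cite[\S\,4.4]{ku} whether this exponential growth, and the logarithmic rate, reflect the truth. We show that they do not, for any group $G$.

\subsection{Statement of the results}\label{sec-statement}

We fix a prime $\ell$ and an isomorphism $\Ql\simeq\Cc$. To express uniformity, we also fix a scheme $B$ of finite type over $\Zz[1/\ell]$, a smooth commutative group scheme $\mcG\to B$ with connected fibres of dimension $d\geq1$, and an immersion of $\mcG$ in a projective space over $B$. From now on, $G$ is the fibre of $\mcG$ at some point of $B$ with values in some finite field $k$. We write $c(X)$ for the complexity of a complex $X$ on $G$. \emph{All constants may depend on $\ell$ and $\mcG$; any other dependency is indicated.}

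We write $X_\chi=X\otimes\mcL_\chi$, where $\mcL_\chi$ is the character sheaf of $\chi$, and $H^j_c(X)=H^j_c(G_{\bar k},X)$. The symbol $X*Y$ denotes convolution with compact support. The \emph{constituents} of a complex are the simple subquotients of its perverse cohomology sheaves, taken over $\bar k$ unless we say otherwise.

We recall the formalism of~\cite[Ch.\,3]{ffk}. If $P$ is perverse, then $\dim H^0_c(P_\chi)$ takes the same value for generic $\chi$. This value is denoted $\dim P$, and $P$ is \emph{negligible} if it is zero. Modulo negligible objects, convolution preserves perverse sheaves and is exact, and it makes them into a tannakian category.

Let $M$ be semisimple, pure of weight $0$ and without negligible constituent, with $r=\dim M\geq1$. Let $K\subset\Un_r$ be a maximal compact subgroup of its arithmetic tannakian group, and let $V=\Cc^r$. Each representation $\rho$ of $K$ defines a perverse sheaf $\rho(M)$, again semisimple, pure of weight $0$ and without negligible constituent. We have $V(M)=M$, and we put $M^\vee=V^\vee(M)$.

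Let $\Xi$ be the group of characters $\xi$ of $K$ such that $\xi(M)$ is supported at the origin, and let $a_\xi$ be the eigenvalue of Frobenius on $\xi(M)$. The set of $g\in K$ such that $\xi(g)=a_\xi$ for all $\xi\in\Xi$ is a coset of $K^{\mathrm{geo}}=\bigcap_\xi\ker\xi$. We denote by $\nu_M$ the Haar probability measure on this coset. If the arithmetic and geometric tannakian groups coincide, it is the Haar measure of $K$.

Finally, let $\mcX$ be the set of characters $\chi$ of $G(k)$ such that $H^*_c(M_\chi)$ is concentrated in degree $0$, has dimension $r$, and is pure of weight $0$. For $\chi\in\mcX$, the eigenvalues of Frobenius define a conjugacy class $\theta(\chi)$ in $\Un_r$, with trace $S(M,\chi)$. We give the space $\Un_r^\sharp$ of conjugacy classes the quotient of the Hilbert--Schmidt metric, and write $\nu_M^\sharp$ for the image of $\nu_M$ in this space.

\begin{theorem}[Power saving]\label{th-main}
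For every $c\geq1$ there exists $\alpha>0$ with the following property. For all $k$, $G$ and $M$ as above with $c(M)\leq c$, the proportion of characters outside $\mcX$ is $O_c(q^{-1})$, and
\begin{equation}\label{eq-main}
\wass\Bigl(\frac1{|\mcX|}\sum_{\chi\in\mcX}\delta_{\theta(\chi)},\ \nu_M^\sharp\Bigr)\ll_c q^{-\alpha}
\end{equation}
if $\mcX$ is not empty. Moreover, summing over all characters, we have
\begin{equation}\label{eq-traces}
\wass\Bigl(\frac1{|G(k)|}\sum_{\chi}\delta_{S(M,\chi)},\ \Tr_*\nu_M\Bigr)\ll_c q^{-\alpha}.
\end{equation}
\end{theorem}

The group $K$ need not be connected, and the constants do not depend on it. A version for conjugacy classes of $K$ is given in Remark~\ref{rm-K}. The geometric input is the following result.

\begin{theorem}[Polynomial complexity]\label{th-complexity}
For every $c\geq1$ there exists $A\geq1$ such that, for every mixed perverse sheaf $M$ on $G$ with $c(M)\leq c$ and every $n\geq1$, each non-negligible constituent $N$ of $M^{*n}$ satisfies $c(N)\leq(2n)^A$.
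\end{theorem}

The exponents in these theorems depend on $c$, and we do not claim that they are close to optimal. When $G$ has no unipotent part, different arguments give more.

\begin{theorem}\label{th-better}
Let $M$ be as in Theorem~\ref{th-main}.
\begin{enumerate}
\item If the fibres of $\mcG$ are semiabelian, then there exists $A$, independent of $M$, such that
\[
c(V^{\otimes n}(M))\leq(2n\,c(M))^A\,r^n\qquad(n\geq1),
\]
and the left-hand side of~\eqref{eq-main} is $\ll_r c(M)\,q^{-1/(Ar^2)}$.
\item If $G=\Gg_m$ and the arithmetic and geometric tannakian groups are equal and connected, then Katz's conjugacy classes are equidistributed in $K$ with rate $O(q^{-1/(\dim K+2)})$ for $\wass$. The implied constant depends on $K\subset\Un_r$ and on the generic rank of $M$.
\end{enumerate}
\end{theorem}

The closest earlier growth estimates that we know concern generic ranks. They are those of Katz on $\Gg_m$~\cite[Ch.\,28]{katz}, which we use in part~(2), and those of Kr\"amer on complex abelian varieties~\cite{kramer}.

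\subsection{Outline of the paper and further questions}

Section~\ref{sec-example} explains the main idea in the case of Gauss sums, and is not used later. Theorem~\ref{th-complexity} is proved in Section~\ref{sec-complexity}, Theorem~\ref{th-main} in Section~\ref{sec-equi}, and Theorem~\ref{th-better} in Section~\ref{sec-better}. We leave two questions open.
\begin{enumerate}
\item Let $t$ and $g$ be the toric and abelian ranks of $G$. Is $c(\rho(M))\ll_c n^{t+2g}\dim\rho$ whenever $\rho$ occurs in $V^{\otimes n}$?
\item For fixed $K$, can the exponent $\alpha$ be chosen to depend only on $\dim K$?
\end{enumerate}

\section{A simple example}\label{sec-example}

Let $G=\Gg_m$ and $F=\mcL_\psi[1]$, where $\psi$ is a non-trivial additive character. Then $-S(F,\chi)$ is the Gauss sum $g(\chi,\psi)$. The object $F^{*n}$ is the Kloosterman sheaf of rank $n$, although its tannakian dimension is $1$. So the bound $c(\rho(M))\ll\dim\rho$, which holds for lisse sheaves on curves, fails for convolution, and some polynomial growth is unavoidable.

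To see why the growth should be no worse, consider the congruence
\[
g(\chi,\psi)^\ell\equiv g(\chi^\ell,\psi^\ell)\pmod\ell .
\]
The right-hand side is the Fourier transform of the direct image of $\mcL_{\psi^\ell}$ by $x\mapsto x^\ell$. Raising to the $\ell$-th power thus becomes a \emph{linear} operation modulo $\ell$. Writing $n$ in base $\ell$, we can reach $g(\chi,\psi)^n$ modulo $\ell$ in $O(\log n)$ steps. Each step multiplies the complexity by a constant, for a total of $n^{O(1)}$.

There are two difficulties in general. If $r>1$, the Gauss sum must be replaced by a formal root of the characteristic polynomial of Frobenius. More seriously, a congruence only controls Euler characteristics. These bound the complexity of perverse sheaves, but convolution powers are usually not perverse. We will therefore enlarge $M$ until they are.

\section{Complexity of convolution powers}\label{sec-complexity}

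\subsection{Basic properties}

Recall that $c(X)$ is the maximum, over generic linear subspaces $L$ of each dimension, of the sum of the Betti numbers of $H^*_c(G\cap L,X)$. We write $\eu$ for the Euler characteristic with compact support, and $k_n$ for the extension of $k$ of degree $n$. We collect the facts that we need.

\begin{theorem}\label{th-facts}
\ 
\begin{enumerate}
\item We have $c(X\otimes Y)\ll c(X)c(Y)$. Verdier duality, $f^*$ and $f_!$ multiply the complexity by a bounded factor, when $f$ ranges over the fibres of a fixed morphism of embedded quasi-projective schemes over a base of finite type over $\Zz[1/\ell]$. In particular, $c(X*Y)\ll c(X)c(Y)$.
\item The following quantities are $\ll c(X)$: the sum of the complexities of the constituents of $X$, with multiplicity; the total dimension of $H^*_c(X)$, and of any stalk of $X$; and, for $X$ on $\Aa^1$, the number of points where some cohomology sheaf is not lisse.
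\item If $P$ is perverse and pure of weight $0$, then $\sum_{x\in G(k)}|t_P(x)|^2\ll c(P)^2$. This sum is $1+O(c(P)^2q^{-1/2})$ if $P$ is geometrically simple.
\item We have $c(\mcL_\chi)\ll1$ for all characters $\chi$ of all the groups $G(k_n)$.
\item If $P$ is perverse and $j\geq1$, then the proportion of characters $\chi$ of $G(k_n)$ with $H^j_c(P_\chi)\neq0$ is $O_P(q^{-nj})$.
\item Let $S$ be a semiabelian variety and $Y$ a variety over $k$, and let $P$ be perverse on $S\times Y$. For characters $\eta$ of $S(k_n)$, the number $\eu(P_\eta)$ is independent of $\eta$, and $\mathrm{pr}_{Y!}(P_\eta)$ is perverse for all but a proportion $O_P(q^{-n})$ of them.
\item A geometrically simple negligible perverse sheaf on $S$ is geometrically isomorphic to $\mcL_\eta\otimes\pi^*Q[\dim H]$, where $H\neq0$ is a connected subgroup, $\pi\colon S\to S/H$ is the quotient map, and $Q$ is perverse.
\end{enumerate}
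\end{theorem}

\begin{proof}
For (1), (2) and (3), see~\cite[\S\S\,6--7]{sffk}. The complexity of the morphism $f$ is bounded because Betti numbers are constructible in families. For a fixed group, (4) is proved in~\cite{ffk}; we treat families in the Appendix. Statement (5) is~\cite[Th.\,2.3]{ffk}. The first part of (6) follows from Deligne's theorem on tame twists~\cite{illusie}. Its second part and (7) are the vanishing and classification theorems of~\cite[\S\,1.1]{zur}, which extend results of Gabber--Loeser~\cite{gl} and Weissauer~\cite{weissauer}.
\end{proof}

Our statements are unaffected if we partition $B$ into finitely many locally closed subschemes, pass to a finite radicial cover, or (by~(1)) change the immersion. By noetherian induction and the structure theory over perfect fields, we may therefore assume the following.
\begin{itemize}
\item The immersion of $\mcG$ is an affine morphism. (Blow up the boundary of the generic fibre.)
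\item Some open subscheme of $\mcG$ with non-empty fibres is a closed subscheme of $\Aa^m_B$.
\item There is a chain of subgroup schemes $0=\mathscr U_0\subset\dots\subset\mathscr U_e\subset\mcG$ with $\mathscr U_i/\mathscr U_{i-1}\simeq\Gg_a$, such that the quotients $\mcG/\mathscr U_i$ are quasi-projective and the last one is semiabelian.
\end{itemize}

We put $|X|=\max_L|\eu(G\cap L,X)|$, where $L$ runs over general linear subspaces of each dimension. This is a seminorm on the Grothendieck group, and $|X|\leq c(X)$. The following converse is a standard consequence of the weak Lefschetz theorem (compare~\cite{sffk}).

\begin{lemma}\label{lm-euler}
If $P$ is perverse on $G$, then $c(P)\ll|P|$.
\end{lemma}

\begin{proof}
The extension by zero of $P$ to projective space is perverse, since the immersion is affine. So are its suitably shifted restrictions $P_i$ to the members $L_i$ of a general flag. Let $b_i$ be the sum of the Betti numbers of $P_i$. By Artin's vanishing theorem on $L_i\smallsetminus L_{i-1}$, the cohomology of $P_i$ in negative degrees has total dimension at most $b_{i-1}$. By duality, so does the cohomology in positive degrees. Hence $b_i\leq|\eu(P_i)|+4b_{i-1}$, and we conclude by induction.
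\end{proof}

\subsection{Sheaves with perverse convolution powers}

The derived category of $G$ is symmetric monoidal for $*$, and idempotents split in it. We can thus form $\Sym^nX$, $\Lambda^nX$ and all other Schur functors, as direct summands of $X^{*n}$. By the K\"unneth formula, they commute with the functors $X\mapsto H^*_c(X_\chi)$.

\begin{lemma}\label{lm-detect}
Let $X$ be a mixed complex on $G$, and let $a\in\Zz$. Suppose that $H^j_c(X_\chi)=0$ for all $j\geq a$ and all characters $\chi$ of all the groups $G(k_n)$. Then $X\in\pD^{<a}$.
\end{lemma}

\begin{proof}
Suppose not. After increasing $a$ and shifting, we may assume that $a=0$, that $X\in\pD^{\leq0}$, and that $\pH^0(X)\neq0$. After extending $k$ and twisting, $\pH^0(X)$ has a geometrically simple quotient $P$ which is pure of weight $0$. In the distinguished triangle $X'\to X\to P$, we have $X'\in\pD^{\leq0}$.

For $j\geq0$, the space $H^j_c(P_\chi)$ injects into $H^{j+1}_c(X'_\chi)$. By Theorem~\ref{th-facts},~(5), it therefore vanishes outside a proportion $O_X(q^{-n(j+1)})$ of the characters of $G(k_n)$. For every $j\in\Zz$, it has bounded dimension, and weights $\leq j$ by~\cite{weil2}. Hence the mean square of $S(P,\chi)$ over these characters is $O_X(q^{-n})$. By the Plancherel formula, this contradicts Theorem~\ref{th-facts},~(3) for large $n$.
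\end{proof}

The next construction is a variant of Beilinson's basic lemma~\cite{beilinson}, arranged so as to work for all twists at once.

\begin{proposition}\label{pr-flat}
Let $M$ be a mixed perverse sheaf on $G$ with $c(M)\leq c$. After a finite extension of $k$, there exist a perverse sheaf $F$ on $G$ with $c(F)\ll_c1$ and a positive integer $R\ll_c1$ such that:
\begin{enumerate}
\item every constituent of $M$ is a constituent of $F$;
\item the complex $F^{*n}$ is perverse for all $n\geq1$;
\item we have $\Lambda^jF=0$ for all $j>R$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: construction.} Let $v\colon\Omega\to G$ be a translate of our fixed affine open subset which meets the support of every constituent of $M$. We view $\Omega$ as a closed subvariety of $\Aa^m$, with coordinates $x_1,\dots,x_m$, and put $P_0=v^*M$.

For a finite set $\Sigma\subset\Aa^1$, let $J_\Sigma$ be the derived direct image of $\Ql$ from $\Aa^1\smallsetminus\Sigma$ to $\Aa^1$. We define inductively
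\[
P_i=P_{i-1}\otimes x_i^*J_{\Sigma_i}\qquad(1\leq i\leq m),
\]
where the set $\Sigma_i$ is subject to two conditions.

First, no constituent of $P_{i-1}$ is supported in a hyperplane $x_i=a$ with $a\in\Sigma_i$. Then the third term of the triangle
\[
P_{i-1}\to P_i\to\bigoplus_{a\in\Sigma_i}P_{i-1}|_{x_i=a}(-1)[-1]
\]
is perverse. Hence $P_i$ is perverse and contains $P_{i-1}$.

Second, let $p_i\colon\Aa^m\to\Aa^{m-i}$ forget the first $i$ coordinates. For a character $\chi$ and a geometric point $y$ of $\Aa^{m-i}$, let $Y_{\chi,y}$ be the restriction of $(p_{i-1})_!(P_{i-1}\otimes\mcL_\chi)$ to the $x_i$-line above $y$. By Theorem~\ref{th-facts},~(1), (2) and (4), it has $O(c(P_{i-1}))$ singular points, uniformly in $\chi$ and $y$. We take $|\Sigma_i|$ to be the least integer exceeding this bound.

We put $F=v_!P_m$. It is perverse because $v$ is affine, it has complexity $O_c(1)$, and it satisfies~(1).

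\emph{Step 2: we have $H^j_c(F_\chi)=0$ for all $j\neq0$ and all $\chi$.} For $j<0$, this is Artin's theorem on $\Omega$. For $j>0$, we prove by induction that $Q_i=(p_i)_!(P_m\otimes\mcL_\chi)$ lies in $\pD^{\leq0}$. This is clear for $i=0$, and the case $i=m$ is our claim.

Let $y$ be a geometric point of $\Aa^{m-i}$ whose closure has dimension $\delta$, and let $Y$ be the restriction of $Q_{i-1}$ to the line above $y$. By induction, $Y\in\pD^{\leq-\delta}$. By the projection formula, $Y$ is the tensor product of $Y_{\chi,y}\otimes J_{\Sigma_i}$ with a constant complex. By the second condition, $Y_{\chi,y}$ is lisse at some $a\in\Sigma_i$. Near $a$, the complex $Y$ is then the derived direct image of its restriction to the complement of $a$. Denoting by $\bar Y$ its extension by zero to $\Pp^1$, we obtain
\[
(Q_i)_y=R\Gamma_c(\Aa^1,Y)=R\Gamma(\Pp^1\smallsetminus\{a\},\bar Y).
\]
The curve $\Pp^1\smallsetminus\{a\}$ is affine, so this complex lies in degrees $\leq-\delta$, as required.

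\emph{Step 3: conclusion.} The sum map $\Omega^n\to G$ is affine, so $F^{*n}\in\pD^{\geq0}$. Step~2 and Lemma~\ref{lm-detect} give $F^{*n}\in\pD^{\leq0}$, which proves~(2). Let $R\ll_c1$ bound all the dimensions $\dim H^0_c(F_\chi)$. If $j>R$, then all twists of $\Lambda^jF$ have zero cohomology, and Lemma~\ref{lm-detect} gives~(3).
\end{proof}

\subsection{The Frobenius congruence}\label{sec-congruence}

Let $Y$ be a variety over $k$, and let $K_0(Y)$ be the Grothendieck group of $\Ql$-complexes on $Y$. The eigenvalues of Frobenius on stalks are $\ell$-adic units. Counting them with signs and reducing them, we attach an element of $\Zz[\overline{\mathbf F}_\ell^\times]$ to each class in $K_0(Y)$ and each point of $Y(k_n)$. We call two classes \emph{congruent}, written $\equiv$, if these elements agree for all points and all $n$.

Congruence is preserved by pullbacks and tensor products. Congruent classes have congruent Euler products, so by the trace formula congruence is also preserved by the functors $f_!$. In particular, congruent classes on $G$ have the same seminorm $|\cdot|$, and congruence is compatible with the ring structure on $K_0(G)$ given by $*$.

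Fix $\phi\in\mathrm{Gal}(\Ql/\mathbf Q_\ell)$ inducing $z\mapsto z^\ell$ on the residue field. Let $X^\phi$ be obtained from $X$ by applying $\phi$ to the coefficients; it has the same complexity as $X$. Let $[\ell]$ denote multiplication by $\ell$ on $G$, and put
\[
\Phi(X)=[\ell]_!X^\phi .
\]
Then $\Phi$ is a ring endomorphism of $K_0(G)$ which preserves congruence, and $c(\Phi(X))\ll c(X)$.

Let $\zeta$ be a primitive $\ell$-th root of unity. For a complex $Z$ with an automorphism $\sigma$ such that $\sigma^\ell=1$, we put $\partial Z=[Z^{\sigma=1}]-[Z^{\sigma=\zeta}]$. We apply this to the cyclic permutation of the factors of $X^{*\ell}$. The result is one of the convolution Adams operations of Rojas-Le\'on~\cite{rojas}, and the next lemma is an instance of Smith theory (compare~\cite{treumann}).

\begin{lemma}\label{lm-smith}
For every complex $X$ on $G$, we have $\partial(X^{*\ell})\equiv\Phi(X)$.
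\end{lemma}

\begin{proof}
The complex $X^{*\ell}$ is the direct image with compact support of $X^{\boxtimes\ell}$ by the sum map. We split $G^\ell$ into the diagonal and its complement $W$. The long exact sequence of excision commutes with $\sigma$, so $\partial(X^{*\ell})$ is the sum of the two contributions.

Since $\ell$ is prime, $\sigma$ acts freely on $W$, and the sum map factors through the quotient $\pi\colon W\to W/\sigma$. A stalk of $\pi_!X^{\boxtimes\ell}$ is a sum of $\ell$ terms permuted cyclically by $\sigma$. Frobenius acts on it as $\sigma^iT$ for some $i$, where $T$ commutes with $\sigma$ and preserves each term. Its eigenvalues on the parts $\sigma=1$ and $\sigma=\zeta$ thus differ by the factor $\zeta^i$, which reduces to $1$. So the contribution of $W$ is congruent to $0$.

On the diagonal, the sum map is $[\ell]$, and the contribution is $[\ell]_!\partial(X^{\otimes\ell})$. For an endomorphism $T$ of a graded vector space and $0<i<\ell$, the alternating trace of $\sigma^iT^{\otimes\ell}$ equals that of $T^\ell$. Applying this to all powers of Frobenius, we see that the eigenvalues of $\partial(X^{\otimes\ell})$, counted with signs, are the $\ell$-th powers of those of $X$. Hence $\partial(X^{\otimes\ell})\equiv X^\phi$.
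\end{proof}

\subsection{Proof of Theorem~\ref{th-complexity}}\label{sec-digits}

Let $F$ and $R$ be given by Proposition~\ref{pr-flat}. For $z\in K_0(G)$, let $\|z\|$ be the least complexity of a complex congruent to $z$. We have
\[
\|z+z'\|\leq\|z\|+\|z'\|,\quad\|zz'\|\ll\|z\|\,\|z'\|,\quad\|\Phi(z)\|\ll\|z\|,\quad|z|\leq\|z\|.
\]

Sending each Schur function to the corresponding Schur functor of $F$ defines a homomorphism from the ring of symmetric functions to $K_0(G)$. It sends the elementary function $e_j$ to $\Lambda^jF$, and the complete function $h_n$ to $\Sym^nF$. As $\Lambda^jF=0$ for $j>R$, it factors through
\[
\mathscr S=\Zz[e_1,\dots,e_R]=\Zz[y_1,\dots,y_R]^{\mathfrak S_R}.
\]
We denote it by $f\mapsto f(F)$. Let $\Psi$ be the ring endomorphism $y_i\mapsto y_i^\ell$. We claim that
\begin{equation}\label{eq-adams}
(\Psi f)(F)\equiv\Phi(f(F))\qquad(f\in\mathscr S).
\end{equation}
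It suffices to check this for $f=e_j$. The eigenspaces of $\sigma$ for $1$ and $\zeta$ on the polynomial functor $(\Lambda^j)^{\otimes\ell}$ have characters $(e_j^\ell+(\ell-1)\Psi e_j)/\ell$ and $(e_j^\ell-\Psi e_j)/\ell$. So $(\Psi e_j)(F)=\partial((\Lambda^jF)^{*\ell})$, and Lemma~\ref{lm-smith} applies.

We now use an expansion in base $\ell$, as in Steinberg's tensor product theorem. Put $y=y_1$. The ring $\mathscr S[y]$ is free over $\mathscr S$ with basis $1,y,\dots,y^{R-1}$, so we can write
\[
y^n=\sum_{0\leq j<R}f_{n,j}\,y^j,\qquad f_{n,j}\in\mathscr S .
\]
For $0\leq a<\ell$, the identity $y^{\ell n+a}=y^a\Psi(y^n)$ gives
\[
f_{\ell n+a,j}=\sum_{0\leq i<R}\Psi(f_{n,i})\,f_{\ell i+a,j}.
\]
The factors $f_{\ell i+a,j}$ range over a finite set depending only on $R$ and $\ell$, so their values at $F$ have norm $O_c(1)$. By~\eqref{eq-adams}, the numbers $\beta_n=\max_j\|f_{n,j}(F)\|$ satisfy $\beta_{\ell n+a}\ll_c\beta_n$. Hence $\beta_n\leq(2n)^{O_c(1)}$ for $n\geq1$.

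We have $h_n=f_{n+R-1,R-1}$, since both sides satisfy the same linear recurrence and the same initial conditions. The complex $\Sym^nF$ is perverse, being a summand of $F^{*n}$. Lemma~\ref{lm-euler} therefore gives
\[
c(\Sym^nF)\ll|h_n(F)|\leq\beta_{n+R-1}\leq(2n)^{O_c(1)}.
\]

Finally, let $N$ be a non-negligible constituent of $M^{*n}$. Since convolution is exact modulo negligible objects, $N$ is a constituent of $F^{*n}$. It is then a constituent of the Schur functor of $F$ attached to a partition $\lambda$ of $n$ with at most $R$ parts. This functor is a summand of $\Sym^{\lambda_1}F*\dots*\Sym^{\lambda_R}F$, so $c(N)\leq(2n)^{O_c(1)}$ by Theorem~\ref{th-facts},~(1) and~(2).\qed

\section{The equidistribution theorem}\label{sec-equi}

\subsection{Negligible sheaves}

The map $\rho\mapsto S(\rho(M),\chi)$ is multiplicative up to Fourier transforms of negligible sheaves. We need to know that these vanish for most $\chi$, with a polynomial dependency on the complexity.

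\begin{lemma}\label{lm-ga}
Let $H\simeq\Gg_a$ be a subgroup of $G$, with quotient map $\pi$. If $E$ is a negligible perverse sheaf on $G$ and $\pi_!E$ is perverse, then $\pi_!E$ is negligible.
\end{lemma}

\begin{proof}
Direct images by isogenies are exact and preserve the tannakian dimension. So we may assume that $G=S\times U$, with $S$ semiabelian and $U\supset H$ unipotent of dimension $e$. By Theorem~\ref{th-facts},~(6), after extending $k$ we can find a character $\eta$ of $S$ such that $\mathrm{pr}_{U!}(E_\eta)$ and its direct image with compact support on $U/H$ are both perverse.

Let $Z$ be the Fourier--Deligne transform~\cite{saibi} of $\mathrm{pr}_{U!}(E_\eta)$ on the Serre dual $\widehat U$, normalized so that its stalk at $\psi$ is $R\Gamma_c(E_{\eta\psi})$. The dual $D$ of $U/H$ is an irreducible divisor in $\widehat U$, and both $Z[e]$ and $Z|_D[e-1]$ are perverse. So $Z$ is concentrated in degree $0$ at the generic points of $\widehat U$ and of $D$. Its ranks there are $\dim E$ and $\dim\pi_!E$, because $\eu(E_{\eta\psi})$ does not depend on $\eta$.

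The first rank is zero. Near the generic point of $D$, the perverse sheaf $Z[e]$ is therefore supported on $D$, so $Z$ is concentrated in degree $1$ at that point. Hence the second rank is also zero.
\end{proof}

\begin{proposition}\label{pr-negligible}
Let $E$ be a negligible perverse sheaf on $G$. The proportion of characters $\chi$ of $G(k)$ such that $H^*_c(E_\chi)\neq0$ is $\ll c(E)^d/q$.
\end{proposition}

\begin{proof}
\emph{The semiabelian case.} For a geometrically simple $Q$, let $H(Q)$ be the largest connected subgroup of $G_{\bar k}$ whose translations preserve the isomorphism class of $Q$. Iterating Theorem~\ref{th-facts},~(7), we write $Q\simeq\mcL_\eta\otimes\pi^*Q'[\dim H]$, with $Q'$ simple and non-negligible on a quotient $G/H$.

We claim that $H=H(Q)$. Otherwise, for every prime $\ell'\nmid q$, the sheaf $Q'$ is invariant under a translation of order $\ell'$. Being simple, it is then a pullback by an isogeny of degree $\ell'$, so $\ell'$ divides $\eu(Q')$ by Theorem~\ref{th-facts},~(6). This is absurd, since $\eu(Q')=\dim Q'\neq0$. It follows that $H(Q)\neq0$ if $Q$ is negligible, and that the condition $H^*_c(Q_\chi)\neq0$ determines the restriction of $\mcL_\chi$ to $H(Q)$.

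Suppose now that $H^*_c(E_\chi)\neq0$. Then $H^*_c(Q_\chi)\neq0$ for some constituent $Q$ of $E$, and hence for all its Galois conjugates, because $\mcL_\chi$ is defined over $k$. Choose conjugates $Q_1,\dots,Q_d$, with repetitions allowed, such that $H'=\sum_iH(Q_i)$ is defined over $k$. By the K\"unneth formula, some constituent $Q''$ of $Q_1*\dots*Q_d$ satisfies $H^*_c(Q''_\chi)\neq0$. The divisible group $H'(\bar k)$ permutes the finitely many constituents of this convolution, so it fixes each of them. Thus $H(Q'')$ contains a non-zero connected subgroup defined over $k$.

Such a subgroup has $\gg q$ rational points, on which $\chi$ is determined by $Q''$. So each $Q''$ accounts for a proportion $O(1/q)$ of the characters. There are $O(c(E)^d)$ possibilities for $Q''$, by Theorem~\ref{th-facts},~(1) and~(2).

\emph{The general case.} We use induction on the length of the chain $(\mathscr U_i)$. Let $H\simeq\Gg_a$ be the fibre of $\mathscr U_1$, with quotient map $\pi$. The complex $\pi_!(E_\chi)$ is perverse unless $E_\chi$ has a constituent which is pulled back from $G/H$~\cite[4.1.2, 4.2.6]{bbd}. For a given constituent of $E$, this condition determines $\chi|_{H(k)}$. So it excludes only $O(c(E))$ of the $q$ characters of $H(k)$.

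For each remaining character, choose an extension $\chi$ to $G(k)$. The perverse sheaf $\pi_!(E_\chi)$ has complexity $\ll c(E)$, and it is negligible by Lemma~\ref{lm-ga}. The other extensions are the products of $\chi$ with the characters of $(G/H)(k)$, so the induction hypothesis for $\pi_!(E_\chi)$ concludes the proof.
\end{proof}

\subsection{The Weyl sums}

Let $M$ be as in Section~\ref{sec-statement}. We say that a function on $K$ or on $\Un_r$ has \emph{degree $\leq n$} if it is a polynomial of degree $\leq n$ in the matrix entries and their conjugates. Let $\widehat K_n$ be the set of irreducible representations of $K$ which occur in $(V\oplus V^\vee)^{\otimes j}$ for some $j\leq n$. Their matrix coefficients span the functions of degree $\leq n$ on $K$, so
\begin{equation}\label{eq-count}
\sum_{\rho\in\widehat K_n}(\dim\rho)^2\leq(n+1)^{2r^2}.
\end{equation}
Let $n_0=\max(d+1,2r+1)$. For $n\geq n_0$, we put
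\[
b_n=\sum_{\rho\in\widehat K_n}c(\rho(M))+\sum_{1\leq j\leq n_0}\bigl(c(M^{*j})+c((M^\vee)^{*j})\bigr).
\]
We call $\chi$ \emph{$n$-regular} if $H^*_c(E_\chi)=0$ for every negligible constituent $E$, taken over $k$, of the complexes
\[
\rho(M)*\rho'(M)\quad(\rho,\rho'\in\widehat K_n),\qquad M^{*j},\quad(M^\vee)^{*j}\quad(j\leq n_0).
\]
By Proposition~\ref{pr-negligible}, the proportion $\varepsilon$ of characters which are not $n$-regular satisfies
\begin{equation}\label{eq-eps}
\varepsilon\ll b_n^{2d}/q.
\end{equation}
Let $\tau_\chi$ be the linear form on polynomial class functions on $K$ such that $\tau_\chi(\Tr\rho)=S(\rho(M),\chi)$. If $\chi$ is $n$-regular, then $\tau_\chi(ff')=\tau_\chi(f)\tau_\chi(f')$ whenever $f$ and $f'$ have degree $\leq n$.

\begin{lemma}\label{lm-regular}
If $\chi$ is $n$-regular, then $\chi\in\mcX$, and $\tau_\chi(f|_K)=f(\theta(\chi))$ for every class function $f$ on $\Un_r$ of degree $\leq n/(2r+1)$.
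\end{lemma}

\begin{proof}
We begin with an argument of Kr\"amer and Weissauer~\cite{kw}. By regularity, the graded space $H^*_c(M_\chi)^{\otimes(d+1)}$ is the cohomology of the perverse sheaf $\pH^0(M^{*(d+1)})_\chi$. It thus lies in degrees between $-d$ and $d$, which forces $H^*_c(M_\chi)$ to be concentrated in degree $0$. Its dimension is at most $r$, since all constituents of $\Lambda^{r+1}M$ are negligible.

Let $e_j=\Tr\Lambda^jV$. The complex $\Lambda^jM$ differs from $(\Lambda^jV)(M)$ by negligible constituents of $M^{*j}$. So, for $j\leq r$, the number $\tau_\chi(e_j)$ is the $j$-th elementary symmetric function of the eigenvalues of Frobenius on $H^0_c(M_\chi)$. These have modulus $\leq1$. The same holds for $M^\vee$, so $|\tau_\chi(\bar e_r)|\leq1$. Since $\tau_\chi(e_r)\tau_\chi(\bar e_r)=1$, there are exactly $r$ eigenvalues, all of modulus $1$.

Thus $\chi\in\mcX$, and the formula holds for $e_1,\dots,e_r$ and $\bar e_r$. A class function of degree $\leq m$ on $\Un_r$ is the product of $\bar e_r^{\,m}$ with a polynomial in the $e_j$ of weighted degree $\leq(r+1)m$. The formula follows by multiplicativity.
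\end{proof}

\begin{lemma}\label{lm-weyl}
For every irreducible representation $\rho$ of $K$, we have
\[
\frac1{|G(k)|}\sum_{\chi\ n\text{-regular}}\tau_\chi(\Tr\rho)=\int\Tr\rho\,d\nu_M+O\bigl(c(\rho(M))\,b_n^dq^{-1/2}\bigr).
\]
\end{lemma}

\begin{proof}
Let $N=\rho(M)$. The Cauchy--Schwarz inequality, the Plancherel formula and Theorem~\ref{th-facts},~(3) show that the other characters would contribute $O(\varepsilon^{1/2}c(N))$ to the left-hand side. By~\eqref{eq-eps}, we may therefore average over all characters, which gives $t_N(0)$.

If $\rho\in\Xi$, then $t_N(0)=a_\rho$, which is the value of the integral. Otherwise, $\rho$ has no non-zero vector fixed by $K^{\mathrm{geo}}$, and the integral vanishes. In this case $N$ is simple over $k$ and not supported at the origin. Its stalk there lies in degrees $\leq-1$, hence has weights $\leq-1$, and $t_N(0)\ll c(N)q^{-1/2}$.
\end{proof}

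\subsection{Quantitative equidistribution}

\begin{proposition}\label{pr-smoothing}
For $n\geq n_0$, the left-hand side of~\eqref{eq-main} is $\ll_r n^{-1}+b_n^{d+1}q^{-1/2}$.
\end{proposition}

\begin{proof}
Let $u$ be a $1$-Lipschitz class function on $\Un_r$ with $u(1)=0$, so that $u\ll_r1$. We extend $u$ to a Lipschitz function on the space of matrices, apply Jackson's approximation theorem, and average under conjugation. This gives a class function $f$ of degree $\leq n/(2r+1)$ with $\|u-f\|_\infty\ll_r1/n$. By orthogonality,
\[
f|_K=\sum_{\rho\in\widehat K_n}\gamma_\rho\Tr\rho,\qquad\gamma_\rho\ll_r1 .
\]
Lemmas~\ref{lm-regular} and~\ref{lm-weyl} then give
\begin{align*}
\frac1{|\mcX|}\sum_{\chi\in\mcX}u(\theta(\chi))
&=\frac1{|G(k)|}\sum_{\chi\ n\text{-regular}}\tau_\chi(f|_K)+O_r(n^{-1}+\varepsilon)\\
&=\int u\,d\nu_M+O_r(n^{-1}+\varepsilon+b_n^{d+1}q^{-1/2}).
\end{align*}
We conclude using $\varepsilon\leq\varepsilon^{1/2}$ and~\eqref{eq-eps}.
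\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-main}]
We have $r\ll c$. For $\rho\in\widehat K_n$, the sheaf $\rho(M)$ has at most $\dim\rho$ constituents over $\bar k$. So Theorem~\ref{th-complexity} for $M\oplus M^\vee$, combined with~\eqref{eq-count}, gives $b_n^{d+1}\leq n^{A}$ for some $A\geq1$ depending only on $c$.

The bound for the complement of $\mcX$ follows from~\eqref{eq-eps} with $n=n_0$, and Lemma~\ref{lm-regular}. Proposition~\ref{pr-smoothing} with $n$ of size $q^{\alpha}$, where $\alpha=1/(2A+2)$, gives~\eqref{eq-main}. The trace is Lipschitz, and the Cauchy--Schwarz inequality shows that
\[
\frac1{|G(k)|}\sum_{\chi\notin\mcX}\bigl(|S(M,\chi)|+r\bigr)\ll_cq^{-1/2},
\]
so~\eqref{eq-traces} follows.
\end{proof}

\begin{remark}\label{rm-K}
One can work with conjugacy classes of $K$, if the constants are allowed to depend on $K$. The graded algebra of polynomials on $\mathrm{End}(V\oplus V^\vee)$ invariant under conjugation by $K$ is finitely generated. Hence there are class functions $f_1,\dots,f_s$ on $K$ such that every class function of degree $\leq n$ is a polynomial of degree $\leq n$ in the $f_i$.

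If $\chi$ is $n$-regular, with $n$ large in terms of $K$, then the numbers $\tau_\chi(f_i)$ satisfy a finite generating set of relations between the $f_i$. They are therefore the values of the $f_i$ at a semisimple element of the tannakian group. This element has the same eigenvalues as $\theta(\chi)$, so it defines a class $\Theta(\chi)$ in $K$. The proof of Proposition~\ref{pr-smoothing} now applies to the classes $\Theta(\chi)$, and gives a power saving on $K$.
\end{remark}

\begin{example}
Let $B$ parameterize monic polynomials $f$ of degree $d$, and let $G(k)=(k[t]/f)^\times$. Depending on the factorization of $f$, the group $G$ may involve non-split tori and unipotent groups. Let $\mathscr F$ be a geometrically irreducible middle-extension sheaf of weight $0$ on the curve $f\neq0$ in $\Aa^1$, which we embed in $G$ by $x\mapsto t-x$. Let $M=\mathscr F(1/2)[1]$, and assume that it is not negligible. For $\chi\in\mcX$, we have
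\[
\det(1-T\theta(\chi))=L(\mathscr F\otimes\chi,q^{-1/2}T),
\]
where the Euler product is over the finite primes not dividing $f$. The zeros of these $L$-functions are thus equidistributed with a power saving which depends only on $\ell$, $d$ and $c(\mathscr F)$.

Suppose for instance that $r\geq2$ and $K^{\mathrm{geo}}\supset\SU_r$. We apply~\eqref{eq-main} to the function $g\mapsto\max(0,\delta-\mathrm{dist}(1,\mathrm{Spec}\,g))$, whose integral is $O_r(\delta^2)$. Taking $\delta=q^{-\alpha/2}$, we find that the central value vanishes for a proportion $O(q^{-\alpha/2})$ of the Dirichlet characters modulo $f$.
\end{example}

\section{Groups without unipotent part}\label{sec-better}

\subsection{Semiabelian varieties}

We assume here that $G$ is an extension of an abelian variety $\mathscr A$ of dimension $g$ by a torus of dimension $t$. The complexity bound is geometric, so we may assume that the torus is split over $B$. We work over $\bar k$, with objects defined over finite fields. A class in $K_0\otimes\mathbf Q$ is \emph{effective} if it is a non-negative combination of perverse sheaves. Note that $\dim=\eu$ on $G$.

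The first lemma is an analogue of Serre's positivity theorem for Koszul Euler characteristics.

\begin{lemma}\label{lm-positive}
If $P$ is perverse on $G\times Y$, then the class of $\mathrm{pr}_{Y!}P$ is effective. In particular, a convolution of effective classes on $G$ is effective.
\end{lemma}

\begin{proof}
We factor the projection into $\Gg_m$-torsors, followed by $\mathscr A\times Y\to Y$.

For a $\Gg_m$-torsor, we imitate Deligne's fibre functor~\cite[Ch.\,3]{katz}. We extend $P$ to the associated $\Pp^1$-bundle, by $j_!$ along the zero section and by $Rj_*$ along the section at infinity. The direct image of this extension is perverse, by Artin's theorem applied to the complement of either section. It has the same class as the direct image of $P$ with compact support, since $j_!$ and $Rj_*$ agree on $K_0$~\cite{laumon1}.

Now let $P$ be perverse on $\mathscr A\times Y$, and let $Z=\mathrm{pr}_{Y!}P$. Let $(\mathscr O,\mathfrak m)$ be the completed local ring of the space of $\ell$-adic characters of $\pi_1(\mathscr A)$ at the trivial character. It is a power series ring. The quotient $\mathscr O/\mathfrak m^a$ defines a unipotent local system on $\mathscr A$, of rank $e_a$ say. Twisting $P$ by it gives a direct image $Z_a$, which is an iterated extension of $e_a$ copies of $Z$.

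Stratify $Y$ by smooth connected strata on which $Z$ has lisse cohomology. On a stratum of dimension $\delta$, choose a point $y$ such that $P|_{\mathscr A\times y}\in\pD^{\leq-\delta}$. The stalk of $Z_a$ at $y$ is $C\otimes^L\mathscr O/\mathfrak m^a$, where $C$ is the Fourier--Mellin transform of $P|_{\mathscr A\times y}$. This is a perfect complex over $\mathscr O$, whose cohomology in degrees $>-\delta$ is torsion by generic vanishing~\cite[Th.\,2]{weissauer}. By the theory of the Hilbert--Samuel function, a matrix of rank $s$ over $\mathscr O$ induces modulo $\mathfrak m^a$ a linear map of rank $(s+o(1))e_a$. Hence $\mathscr H^j(Z_a)$ has rank $o(e_a)$ on this stratum for $j>-\delta$.

The complex $Z_a$ is an iterated extension of shifted extensions by zero of simple lisse sheaves on the strata, taken from a fixed finite list. We have shown that all but $o(e_a)$ of these pieces lie in $\pD^{\leq0}$. So $\pH^j(Z_a)$ has length $o(e_a)$ for $j>0$. The same argument for the Verdier dual, in which the linear maps are replaced by transposes of maps of the same kind, treats $j<0$. Thus $e_a[Z]=[\pH^0(Z_a)]+o(e_a)$, and $[Z]$ is effective.
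\end{proof}

For a power $b$ of $\ell$, we put $\mathscr D=b^{-t-2g}[b]^*$, where $b^{t+2g}$ is the degree of $[b]$. We write $z\sim z'$ if $\eu(z\otimes X)=\eu(z'\otimes X)$ for all $X$. This relation preserves $|\cdot|$, and it is compatible with $*$, $[b]^*$ and $[b]_!$ by the projection formula. Theorem~\ref{th-facts},~(6) and the identity $z*[b]^*z'=[b]^*([b]_!z*z')$ give
\begin{equation}\label{eq-dilate}
[b]_!\mathscr Dz\sim z,\qquad\mathscr Dz*\mathscr Dz'\sim\mathscr D(z*z').
\end{equation}

We embed $G$ by a very ample divisor $D$ on its standard compactification, which is a fibre product of $t$ projective line bundles over $\mathscr A$. The operator $\mathscr D$ then satisfies an inequality of Lasota--Yorke type.

\begin{lemma}\label{lm-contract}
If $b$ is large enough in terms of $\mcG$, then $|\mathscr Dz|\leq\max(\dim z,|z|/2)$ for all effective $z$.
\end{lemma}

\begin{proof}
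We have $\eu(\mathscr Dz)=\dim z$. Let $Z$ be a general linear section of $G$ of codimension $i\geq1$. By Lemma~\ref{lm-euler}, applied to $z$ and to the shifted perverse sheaf $[b]_!\Ql{}_{,Z}$, we have
\[
|\eu(Z,[b]^*z)|=|\eu(z\otimes[b]_!\Ql{}_{,Z})|\ll|z|\max_{Z'}|\eu(Z\cap[b]^{-1}Z')|,
\]
where $Z'$ runs over general linear sections, of codimension $i'\geq0$.

The logarithmic tangent bundle of the compactification is trivial, and $[b]$ extends to a log-\'etale map. The closure of $Z\cap[b]^{-1}Z'$ is thus a smooth complete intersection, transverse to the boundary, and
\[
\eu(Z\cap[b]^{-1}Z')=\deg\Bigl(\frac D{1+D}\Bigr)^i\Bigl(\frac{[b]^*D}{1+[b]^*D}\Bigr)^{i'}.
\]
Numerically, $[b]^*D=bD_1+b^2D_2$, where $D_1$ is supported on the boundary and $D_2$ comes from $\mathscr A$. Each monomial contains at most $d-1$ factors $[b]^*D$, and $D_2^{g+1}=0$. The degree is therefore $O(b^{d-1+g})=O(b^{t+2g-1})$, and $\eu(Z,\mathscr Dz)\ll|z|/b$.
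\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-better}, (1)]
Fix such a $b$. Say that an effective class $z$ of dimension $1$ has \emph{scale $\leq j$} if $|\mathscr D^jz|=1$. By Lemma~\ref{lm-contract}, this holds as soon as $2^j\geq|z|$, and it remains true for larger $j$.

If $z$ and $z'$ have scale $\leq j$, then $|\mathscr D^j(z*z')|\ll1$, by~\eqref{eq-dilate}, Lemma~\ref{lm-euler} and Theorem~\ref{th-facts},~(1). The class $z*z'$ is effective by Lemma~\ref{lm-positive}, so it has scale $\leq j+O(1)$. By repeated doubling, a product $z$ of $n$ classes equal to $[M]/r$ or $[M^\vee]/r$ has scale $\leq j$ for some $j\ll\log(2n\,c(M))$. The first relation in~\eqref{eq-dilate} gives $|z'|\ll|\mathscr Dz'|$ for effective $z'$, whence $|z|\leq(2n\,c(M))^{O(1)}$.

The non-negligible part of the effective class $r^nz$ is the corresponding tensor product in the tannakian category. By Lemma~\ref{lm-euler}, we obtain
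\begin{equation}\label{eq-mixed}
c\bigl((V^{\otimes n_1}\otimes V^{\vee\otimes n_2})(M)\bigr)\leq(2n\,c(M))^{O(1)}r^{n},\qquad n=n_1+n_2,
\end{equation}
which contains the first assertion.

Each $\rho\in\widehat K_n$ occurs in an irreducible representation of $\Un_r$ whose highest weight $\lambda$ satisfies $|\lambda_i|\leq n$. We write this representation as $\mathbf S_\kappa V\otimes(\det V^\vee)^{n^2}$, where $\kappa_i=\lambda_i+n^2$. If a partition $\kappa$ of $m$ has parts $m/r+O_r(\sqrt m)$, then the formulas of Frobenius and Stirling show that $\mathbf S_\kappa V$ has multiplicity $\gg_rr^mm^{-O(r^2)}$ in $V^{\otimes m}$. This applies to both factors, so~\eqref{eq-mixed} gives $c(\rho(M))\ll_r(n\,c(M))^{O(r^2)}$.

Hence $b_n^{d+1}\ll_r(n\,c(M))^{A'r^2}$ for some $A'$ independent of $M$. We apply Proposition~\ref{pr-smoothing} with $n$ of size $c(M)^{-1}q^{1/(4A'r^2)}$. If this is less than $n_0$, the claimed bound is trivial.
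\end{proof}

\subsection{The multiplicative group}

Let $G=\Gg_m$. We write $\rk$ for the generic rank and $\star$ for the tannakian tensor product.

\begin{proposition}\label{pr-gm}
For $\rho\in\widehat K_n$, we have $\rk\rho(M)\leq(2r+3)\,n\rk(M)\dim\rho$.
\end{proposition}

\begin{proof}
\emph{Step 1: tameness at $0$ is preserved by convolution.} Let $P$ and $P'$ be tame at $0$. We compute $P*P'$ using the proper family of curves $yz=x$ in $\Pp^1\times\Pp^1$. At each point of the fibre $x=0$, one coordinate vanishes, say $z$. Near that point, $P'(z)$ is an iterated extension of Kummer sheaves $\mcL_\eta(z)=\mcL_\eta(x)\otimes\mcL_{\bar\eta}(y)$. If $y\neq0$, we obtain constant families twisted by $\mcL_\eta(x)$, so the nearby cycles are tame. If $y=0$, we have a tame sheaf at an ordinary double point, and the nearby cycles are again tame~\cite[2.23]{rz}.

\emph{Step 2: the tame case.} For $P$ pure of weight $0$, let $m_\eta(P)$ be the multiplicity of the tame character $\eta$ in the local monodromy at $0$. Consider the Frobenius-equivariant fibre functor $P\mapsto H^0(\Aa^1_{\bar k},j_!P_{\bar\eta})$. The negative weights of this space are the negatives of the sizes of the Jordan blocks of type $\eta$ at $0$~\cite[Ch.\,3, Ch.\,16]{katz}. Their sum is thus $-m_\eta(P)$.

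If $N$ is a summand of $P^{\star n}$, then each of its $\dim N$ weights is at least $-n\,m_\eta(P)$. Hence $m_\eta(N)\leq n\,m_\eta(P)\dim N$. If $P$ is tame at $0$, then so is $N$ by Step~1, and summing over $\eta$ gives
\[
\rk N\leq n\rk(P)\dim N.
\]

\emph{Step 3: reduction to the tame case.} Let $a=\rk M$. Let $\Gamma=\mcL_\psi(1/2)[1]$; this object is invertible, and $\Gamma^{\star j}$ has rank $|j|$. Convolution with $\Gamma$ is inversion followed by the Fourier transform. By Laumon's local Fourier transform~\cite[\S\,2.4]{laumon2}, the positive slopes of $P\star\Gamma$ at $0$ are the numbers $s/(1-s)$, where $s$ runs over the slopes of $P$ at $0$ with $0<s<1$. So the inverse of each positive slope decreases by $1$.

The positive slopes of $M$ and $M^\vee$ are at least $1/a$. Hence $P=(M\oplus M^\vee)\star\Gamma^{\star a}$ is tame at $0$. We now use Katz's inequality~\cite[Ch.\,28]{katz}
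\[
\rk(P_1\star P_2)\leq\rk(P_1)\dim P_2+\rk(P_2)\dim P_1 .
\]
It gives $\rk P\leq2a(r+1)$. For some $j\leq n$, the object $N=\rho(M)\star\Gamma^{\star aj}$ is a summand of $P^{\star j}$. By Step~2 and the same inequality,
\[
\rk\rho(M)\leq\rk N+aj\dim\rho\leq(2r+3)\,an\dim\rho.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-better}, (2)]
Katz attaches a class $\Theta(\chi)$ in $K$ to all but at most $2\rk M$ characters, with $\Tr\rho(\Theta(\chi))=S(\rho(M),\chi)$ for all $\rho$. For the other characters, we still have $|S(\rho(M),\chi)|\leq\dim\rho$~\cite[Ch.\,4--5]{katz}. Let $\mu$ be the conjugation-invariant probability measure defined by these classes.

The irreducible representation $\rho_\lambda$ of highest weight $\lambda\neq0$ lies in $\widehat K_n$ for some $n\ll_K\|\lambda\|$. The average of $S(\rho_\lambda(M),\chi)$ over all $\chi$ is $t_{\rho_\lambda(M)}(1)$, whose modulus is at most $q^{-1/2}\rk\rho_\lambda(M)$. By Proposition~\ref{pr-gm}, the Fourier coefficients of $\mu$ satisfy $\widehat\mu(\lambda)\ll\|\lambda\|\dim(\rho_\lambda)q^{-1/2}$. Borda's inequality~\cite{borda}, in the form~\cite[Th.\,4.1]{ku}, gives
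\[
\wass(\mu,\nu_M)\ll\frac1T+\Bigl(\sum_{0<\|\lambda\|\leq T}\frac{|\widehat\mu(\lambda)|^2}{\|\lambda\|^2}\Bigr)^{1/2}\ll\frac1T+\frac{T^{(\dim K)/2}}{q^{1/2}}
\]
for $T\geq1$. We take $T=q^{1/(\dim K+2)}$.
\end{proof}

\begin{example}
For the sums of Kurlberg, Rosenzweig and Rudnick considered in~\cite[Ex.\,4.12]{ku}, we have $K=\SU_2$. Their distribution modulo $p$ is therefore at distance $O(p^{-1/5})$ from the Sato--Tate measure, instead of $O(1/\log p)$.
\end{example}

\subsection{Final remarks}

Kowalski and Untrau meet the same logarithmic loss in Deligne's theorem, when the base has dimension at least $2$ and the characteristic varies. The argument of Section~\ref{sec-digits} also applies there. Let $\mathscr F$ be lisse on a smooth variety in a fixed family. We replace convolution by the tensor product, $F$ by $\mathscr F$, and $\Phi$ by $X\mapsto X^\phi$. The congruence~\eqref{eq-adams} is then clear on stalks, and $\Sym^n\mathscr F$ is perverse up to a shift. This gives $c(\Sym^n\mathscr F)\leq(2n)^A$, where $A$ depends only on $\ell$, the family and $c(\mathscr F)$. For Betti number bounds which are linear in the rank, in terms of ramification, see the work of Hu and Teyssier~\cite{ht}.

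\section*{Appendix: the complexity of character sheaves}

We prove Theorem~\ref{th-facts},~(4). The statement is geometric. By noetherian induction, we may thus assume that $B$ is integral, and replace it by any scheme of finite type which dominates it.

In the geometric generic fibre, choose smooth curves $C_1,\dots,C_d$ through the origin, with independent tangent lines. The sum map $s\colon C_1\times\dots\times C_d\to G$ is \'etale at the origin. By Rosenlicht's theorem~\cite[Ch.\,III, V]{serre}, each inclusion $C_i\to G$ factors through a homomorphism from a generalized jacobian, of modulus $\mathfrak m_i$ say. After replacing $B$, these data and their properties extend to the whole family.

Consider now a fibre over a finite field, and a character $\chi$. The pullback of $\mcL_\chi$ to each generalized jacobian is a character sheaf. By class field theory~\cite[Ch.\,VI]{serre}, the rank one sheaf $\mcL_\chi|_{C_i}$ has conductor at most $\mathfrak m_i$, and hence has bounded complexity~\cite[Th.\,7.3]{sffk}. The sheaf $s^*\mcL_\chi$ is the external product of these restrictions, so $c(s_!s^*\mcL_\chi)\ll1$.

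Over a dense open subset of $G$, the map $s$ is finite \'etale and $\mcL_\chi$ is a summand of $s_!s^*\mcL_\chi$. Thus $\mcL_\chi[d]$ is a constituent of $s_!s^*\mcL_\chi$, and Theorem~\ref{th-facts},~(2) concludes the proof.

\end{document}
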